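\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Mbf}{\mathbf M}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Ffr}{\mathfrak F}
\newcommand{\abf}{\mathbf a}
\newcommand{\bbf}{\mathbf b}
\newcommand{\Fbf}{\mathbf F}
\newcommand{\msf}{\mathsf m}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
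\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[A collar theorem for $G_2$-instantons]{A collar theorem for the gauge theoretic compactification of the moduli space of $G_2$-instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$G_2$-instantons, ideal connections, Donaldson--Uhlenbeck compactification, associative submanifolds, Fueter sections, wall crossing}
\subjclass[2020]{53C07, 53C29, 53C38, 58D27}

\begin{abstract}
We determine the structure of the compactified moduli space of $G_2$-instantons near an ideal connection, in the situation that Donaldson and Segal identified as the basic source of wall crossing. Let $(B,P)$ consist of an acyclic $\SU(2)$-instanton and an unobstructed associative submanifold of multiplicity one. We show that $(B,P)$ can be a limit of smooth instantons only if a linear Dirac operator on $P$ has a kernel: branched harmonic spinors do not occur. Suppose that in a one-parameter family of $G_2$-structures a simple eigenvalue of this operator crosses zero transversally, with a nowhere vanishing eigenspinor. We prove that an entire neighbourhood of $(B,P)$ in the compactification is then a half-open interval. For arbitrary multiplicity and any simple structure group, we prove that Walpuski's gluing construction is surjective.
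\end{abstract}
\maketitle

\section{Introduction}

A compactification of a moduli space of connections is only as useful as our knowledge of it near the points that have been added. In dimension four, the model result is Donaldson's collar theorem \cite{Do}: \emph{every} sufficiently concentrated instanton of charge one comes from Taubes' gluing construction \cite{Ta1}, so that the compactified moduli space is a manifold with boundary near its ideal points. In higher dimensions, curvature concentrates along calibrated cycles of codimension four, and Tian \cite{Ti} showed how to compactify by adding connections coupled to such cycles. For Hermitian-Yang-Mills connections on a projective manifold, Greb, Sibley, Toma and Wentworth \cite{GSTW} proved that the resulting space is a complex algebraic space, by comparing it with moduli spaces of coherent sheaves. In \cite[Sect.~1.6]{GSTW} they point to two matters which their method leaves open. One is the structure of a neighbourhood of an ideal connection. The other is the compactification in the remaining geometries of the programme of Donaldson, Thomas and Segal \cite{DT,DS}, where there are no sheaves to compare with. This paper treats the first question in the central case of the second, that of $G_2$-manifolds.

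\subsection{Ideal instantons and the Donaldson--Segal picture}
Let $\phi_t$, $|t|<1$, be a smooth family of torsion free $G_2$-structures on a closed connected $7$-manifold $Y$, with metrics $g_t$ and dual $4$-forms $\psi_t$. Let $G$ be a compact connected Lie group with simple Lie algebra. A connection $A$ on a $G$-bundle is a \emph{$\phi_t$-instanton} if $\psi_t\wedge F_A=0$. We write $\Mcal$ for the space of pairs $(t,[A])$, where $A$ is a smooth $\phi_t$-instanton on any $G$-bundle, and $\overline\Mcal$ for the space obtained by adding all limits in the sense of Uhlenbeck and Tian.

We shall study the ideal points $(B,kP)$, at $t=0$ say, where $B$ is a smooth instanton, $P$ is a compact connected embedded associative submanifold, and $k\geq1$. A sequence $(t_i,[A_i])$ \emph{converges to} $(B,kP)$ if $t_i\to0$, if $A_i\to B$ in $C^\infty_{loc}(Y\setminus P)$ for suitable identifications of the bundles over $Y\setminus P$, and if
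\[
\|F_{A_i}\|_{L^2}^2\longrightarrow\|F_B\|^2_{L^2}+k\vol(P)\ .
\]
Here norms are normalised so that an instanton of charge one on $\R^4$ has energy one. We call $(B,kP)$ \emph{nondegenerate} if $B$ is acyclic and $P$ is unobstructed, that is, if their deformation operators are invertible. Both operators have index zero. In this case $B$ and $P$ extend to families $B_t$ and $P_t$.

Donaldson and Segal \cite[Sect.~6]{DS} proposed that smooth instantons near $(B,kP)$ are governed by \emph{Fueter sections} of a bundle $\Mbf\to P$, whose fibres are the moduli spaces of framed instantons of charge $k$ on the normal spaces (see also Haydys \cite{Ha1}). Such sections should exist for isolated values of $t$, and at each of these values one instanton should be created or destroyed. Walpuski \cite{Wa} proved the existence half of this prediction: an unobstructed Fueter section can be glued to $B$ to give a family of instantons. To conclude anything about the number of instantons one needs the other half, which says that there are no further instantons near the ideal point. See \cite[Sects.~4--6]{Ha2} for a discussion of this gap.

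\subsection{The collar theorem}
Let $G=\SU(2)$ and $k=1$. For each spin structure $\mathfrak s$ on $P$, the tensor product of the spinor bundle with the rank two bundle carrying $B$ has a real form $W_{\mathfrak s}$ of rank four. Let $\Dcal_{t,\mathfrak s}$ be the Dirac operator on $W_{\mathfrak s}$ defined by $P_t$ and $B_t$, and set $\mathcal H=\bigoplus_{\mathfrak s}\ker\Dcal_{0,\mathfrak s}$. Our main result is the following.

\begin{thm}[{\sc Collar theorem}]\label{thm:collar}
Let $G=\SU(2)$, and let $(B,P)$ be a nondegenerate ideal point of multiplicity one.
\begin{enumerate}
\item If $\mathcal H=0$, then $(B,P)$ does not belong to $\overline\Mcal$.
\item Suppose that $\mathcal H$ is spanned by one nowhere vanishing spinor, and that the corresponding eigenvalue of $\Dcal_{t,\mathfrak s}$ has nonzero derivative at $t=0$. Then $(B,P)$ has a neighbourhood in $\overline\Mcal$ that is homeomorphic to $[0,\varepsilon)$. The point $0$ corresponds to $(B,P)$, and all other points are regular points of $\Mcal$.
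\end{enumerate}
\end{thm}

Here \emph{regular} means that the connection has no infinitesimal automorphisms and that the linearised equation, with $t$ among the unknowns, is surjective. No assumption is made on the way in which nearby instantons concentrate. Since $W_{\mathfrak s}$ has rank four and $P$ has dimension three, (1) and (2) are the cases that a count of dimensions predicts in one-parameter families. We obtain the wall crossing formula proposed in \cite{DS}, modulo two.

\begin{cor}[{\sc Wall crossing}]\label{cor:wall}
Let $G=\SU(2)$, fix $c\in H^4(Y,\R)$, and let $\Mcal_c\subset\Mcal$ be defined by $c_2=c$ and $t_-\leq t\leq t_+$. Assume that all points of $\Mcal_c$ are regular, that those with $t=t_\pm$ are acyclic, and that all ideal limits of $\Mcal_c$ are nondegenerate of multiplicity one and lie over $(t_-,t_+)$. Assume also that every nondegenerate pair $(B,P)$ over $(t_-,t_+)$ with $c_2(B)+[P]=c$ falls under one of the two cases of Theorem \ref{thm:collar}. Then the numbers of instantons at $t_+$ and at $t_-$ differ, modulo two, by the number of such pairs for which $\mathcal H\neq0$.
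\end{cor}

It is not clear beforehand that a linear operator should control the problem. The fibre of $\Mbf$ is $\R^4\times(W_{\mathfrak s}\setminus0)/\pm1$, so the natural limiting objects are \emph{two-valued} harmonic spinors, branched along an unknown set (cf.\ \cite[Sect.~6]{Ha2}). Our second result excludes the branching.

\begin{thm}[{\sc No branching}]\label{thm:linear}
Let $G=\SU(2)$, and let $(t_i,[A_i])$ converge to a nondegenerate ideal point $(B,P)$ of multiplicity one. Then there are a spin structure $\mathfrak s$, a smooth nonzero spinor $s\in\ker\Dcal_{0,\mathfrak s}$, and scales $h_i\to0$ with the following property. Along a subsequence, the restrictions of $A_i$ to the normal discs of $P_{t_i}$, magnified by $h_i^{-1}$, converge to the centred framed instantons $\pm s(x)$, locally uniformly on $\{x\in P\mid s(x)\neq0\}$.
\end{thm}

\subsection{Surjectivity of gluing in arbitrary charge}
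Now let $G$ and $k$ be arbitrary. We say that a sequence converging to $(B,kP)$ is \emph{modelled on} a section $v$ of $\Mbf$ if, for some choice of scales, its magnified restriction to the normal disc at $x$ converges to $v(x)$ for almost every $x$ (see Definition \ref{def:modelled}). Such instantons have a well defined \emph{scale} $\ell$, which is essentially the radius of the tube around $P_t$ that contains half of the charge (see Section \ref{sec:scale}).

\begin{thm}[{\sc Surjectivity of gluing}]\label{thm:unique}
Let $(B,kP)$ be nondegenerate, and let $v$ be an unobstructed Fueter section of $\Mbf$. If $(t_i,[A_i])$ and $(t_i',[A_i'])$ are modelled on $v$ and have the same scales, then $t_i=t_i'$ and $[A_i]=[A_i']$ for large $i$. Moreover, these are regular points of $\Mcal$ at which $\ell$ is a local coordinate.
\end{thm}

Along the family constructed in \cite{Wa} the scale takes every small value. Hence, any sequence modelled on $v$ eventually lies in that family.

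\subsection{The method and its relation to earlier work}
Weak convergence only gives information on most normal discs, whereas uniqueness requires control on all of them. Let $h$ be the root mean square distance of the concentrated curvature from $P$. In Section \ref{sec:apriori} we show that the second moment of the curvature on the normal discs is almost subharmonic on $P$, and that its Laplacian controls the tangential curvature. This gives the sharp decay $|F_A-F_B|\leq Ch^2r^{-4}$ at distance $r\gg h$ from $P$. It also bounds the tangential energy by the \emph{first} power of the oscillation of the bubbles. In Section \ref{sec:uniform} we observe that this weak bound is enough for an iteration over all scales between $1$ and $h$, which upgrades almost everywhere convergence to uniform convergence. Branching is then excluded in Section \ref{sec:one} by means of $\pi_4(\SU(2))=\Z/2$. Finally, in Section \ref{sec:unique} we estimate the difference of two instantons in a norm in which the largest quadratic term is kept together with the linear operator.

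Several of these ideas have a history. The use of second moments follows Allard \cite{Al}, and the role of a subharmonic quantity is that of a convex function in the regularity theory of harmonic maps \cite{HKW}. The projection of an almost anti-self-dual connection to the moduli space is due to Taubes \cite{Ta1}. The class in $\pi_4(\SU(2))$ is the one studied by Atiyah and Jones \cite{AJ} and responsible for Witten's anomaly \cite{Wi}. The prototype of a surjectivity theorem for an adiabatic limit is that of Dostoglou and Salamon \cite{DoSa}. For large mass monopoles near a smooth calibrated submanifold, convergence to a Fueter section or to a multivalued harmonic form has recently been obtained in \cite{Mon}.

\subsection{Open questions and further directions}
Our results do not define an invariant of $G_2$-manifolds. Singular limits $B$, singular cycles $P$, and Fueter sections of higher charge that meet the ideal strata remain untreated, and Corollary \ref{cor:wall} excludes them by assumption. We also do not address whether the nondegeneracy conditions can be achieved by varying $\phi_t$ among torsion free structures. They are the conditions of \cite{Wa}, where it is remarked that no example with the required transversality in $t$ is known. It would be natural to extend both \cite{Wa} and the present paper to the tamed structures of \cite{DS}.

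\subsection{Organisation of the paper and conventions}
Section \ref{sec:background} contains background and fixes a gauge. The estimates occupy Sections \ref{sec:apriori} and \ref{sec:uniform}. Theorem \ref{thm:linear} is proved in Section \ref{sec:one}, and the remaining results in Section \ref{sec:unique}.

When a sequence is understood we drop the index $i$, and we write $B$, $\psi$ for $B_{t_i}$, $\psi_{t_i}$. Estimates are asserted for large $i$, with constants $C$ independent of $i$. The charge density of a curvature form is $c(F)=-\langle F\wedge F\rangle$. Balls in $P$ are denoted by $\BB_\rho(x)$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

We use Uhlenbeck's theorems on Coulomb gauges and on removable point singularities in dimension four \cite{U1,U2}. We also use \emph{$\varepsilon$-regularity} \cite{Na}: if a Yang-Mills connection on a $7$-ball of radius $\rho$ has $\rho^{-3}\int|F|^2$ sufficiently small, then $|F|^2\leq C\rho^{-7}\int|F|^2$ on the ball of half the radius.

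\section{Instantons, associative submanifolds, and Fueter sections}\label{sec:background}
The material of the first two subsections is standard, and details can be found in \cite[Sects.~2--4]{Wa}.

\subsection{Normal coordinates}
The deformation operator of an instanton $A$ is the self-adjoint Dirac operator
\[
L_A(\xi,b)=\bigl(d_A^*b,\ d_A\xi+*(\psi\wedge d_Ab)\bigr)
\]
on $\Omega^0\oplus\Omega^1$, with values in the adjoint bundle. We abbreviate $L_A(0,b)$ by $L_Ab$.

Fix a nondegenerate ideal point $(B,kP)$, and let $E$ be the bundle of $B$. After applying diffeomorphisms that depend smoothly on $t$, we may assume that $P_t=P$, and that the normal exponential maps of all $g_t$ give the same identification of a neighbourhood of $P$ with a disc bundle in a Euclidean bundle $\pi:N\to P$. Let $r$ be the distance from $P$, and let $\sigma_\tau$ be multiplication by $\tau$ in $N$. For a small $r_0$, depending only on $\phi_t$, $P$ and $B$, we set
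\[
U=\{r\leq r_0\}\ ,\qquad U_x=U\cap N_x\ ,\qquad Y'=\{r\geq r_0\}\ ,\qquad \beta=\chi(2r/r_0)\ .
\]
After gauge transformations, radial parallel transport by $B_t$ gives an identification $E|_U=\pi^*E|_P$ which is independent of $t$. Then $B_t=\pi^*B_t+O(r)$, where $\pi^*B_t$ is the pullback of $B_t|_P$.

The normal connection splits a $1$-form into its vertical and horizontal parts, $b=b^V+b^H$. It splits a $2$-form into vertical, mixed and horizontal parts, $f=f^V+f^M+f^H$. We write $f^T=f^M+f^H$, and we let $f^\pm$ be the self-dual and anti-self-dual parts of $f^V$. An oriented orthonormal frame $e_a$ of $T_xP$ determines self-dual forms $\omega_a$ on $N_x$ with $|\omega_a|^2=2$, and complex structures $I_a$. We set $\gamma(\sum e^a\wedge\Xi_a)=\sum I_a\Xi_a$.

The form $\psi_t$ is constant in a radially parallel frame. By the Jacobi equation, such a frame differs from a horizontal and vertical frame by $O(r)$ in the horizontal block and by $O(r^2)$ in the other blocks. The equation $\psi_t\wedge f=0$ therefore reads
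\begin{equation}\label{eq:split}
\gamma(f^M)=O(r|f^T|+r^2|f|)\ ,\qquad f^+=\tfrac12\sum_{\rm cyclic}f(e_b,e_c)\,\omega_a+O(r|f^T|+r^2|f|)\ ,
\end{equation}
where the error terms are linear in $f$ and depend smoothly on the point and on $t$. In particular, $2|f^+|^2=|f^H|^2$ to leading order.

\subsection{The instanton moduli bundle}
Let $M_k$ be the hyperk\"ahler manifold of framed anti-self-dual (ASD) connections of charge $k$ on $\R^4$ \cite{Ta2}. A framing is determined by a trivialisation near infinity in which the connection form is square integrable. Transporting the framing inwards along rays gives the \emph{radial form} $\abf_I$ of $I\in M_k$, which is a connection form on $\R^4\setminus0$. We write $\msf(I)=\int|z|^2|F_I|^2$.

The tangent space $T_IM_k$ is the $L^2$-kernel of $D_I=d_I^*\oplus d_I^+$, and its elements are $O(|z|^{-3})$. The orthogonal projection $\pr_I$ onto it commutes with the $I_a$. It annihilates $D_I^*\zeta$ whenever $\zeta/|z|$ and $D_I^*\zeta$ are square integrable, and $D_I^*$ is injective on such $\zeta$.

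Let $\Mbf\to P$ be the bundle with fibre $M_k$ associated with $N$ and $E|_P$. It carries a connection induced by the normal connection and by $B_t$. The \emph{Fueter operator} is $\Ffr_tv=\sum I_a\nabla_{e_a}v$. Let $\alpha=\abf+\varphi$ be a $1$-form on $N\setminus P$, with vertical part $\abf$ and horizontal part $\varphi$. We denote the mixed curvature of $\pi^*B_t+\alpha$ by $\Xi=\nabla\abf-d_{\abf}\varphi$, and we set $\Fcal_t(\alpha)=\gamma(\Xi)$. If $\abf$ represents a section $v$, and if $\varphi/|z|$ and $\Xi$ are square integrable, then
\begin{equation}\label{eq:proj}
\pr_v\Xi=\nabla v\ ,\qquad \pr_v\Fcal_t(\alpha)=\Ffr_tv\ .
\end{equation}

\begin{defi}
A smooth section $v$ of $\Mbf$ with $\Ffr_0v=0$ is \emph{unobstructed} if the kernel of the linearisation $d\Ffr_v$ is spanned by the infinitesimal dilation of $v$, and if $\partial_t\Ffr_t(v)|_{t=0}$ is not in the image of $d\Ffr_v$.
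\end{defi}

\begin{thm}[Walpuski, {\cite[Thm.~1.2]{Wa}}]\label{thm:walpuski}
If $(B,kP)$ is nondegenerate and $v$ is an unobstructed Fueter section, then there is a family $(t(\lambda),[A_\lambda])$ in $\Mcal$ that converges to $(B,kP)$ as $\lambda\to0$, with bubble $v(x)$ at each $x\in P$.
\end{thm}

For $G=\SU(2)$ and $k=1$ we have $\Mbf=N\times_P(W_{\mathfrak s}\setminus0)/\pm1$ for any $\mathfrak s$, the first factor being the centre of mass. The Fueter operator is then the sum of the deformation operator $\Dcal_N$ of $P$ and of $\Dcal_{t,\mathfrak s}$. We scale the norm on $W_{\mathfrak s}$ so that $\msf(0,\pm s)=|s|^2$.

\subsection{A preferred gauge}
Let $(t_i,[A_i])$ converge to $(B,kP)$. Since $B$ is acyclic, its adjoint bundle has no nonzero parallel section over $Y'$ if $r_0$ is small. By the implicit function theorem for the Neumann problem, we may change the identifications of the bundles over $Y'$ by gauge transformations tending to the identity, so that $a=A-B$ satisfies $d_B^*a=0$ on $Y'$ and $a(\partial_r)=0$ on $\partial Y'$. We extend the identification to $U\setminus P$ by radial parallel transport, and we call it $u$. Then $a$ is locally Lipschitz, and $a(\partial_r)=0$ on $U\setminus P$. Set
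\[
f=F_A-F_B=d_Ba+a\wedge a\ .
\]
For each $i$ the form $f$ is bounded and $a=O(1/r)$. As $P$ has codimension four, the identities below hold across $P$ in the sense of distributions. The Bianchi identity and the relation $*f=-\phi\wedge f$ give
\begin{equation}\label{eq:f}
\psi\wedge f=0\ ,\qquad |d_Af|+|d_A^*f|\leq C|a|\ .
\end{equation}
Integrating $f(\partial_r,\cdot)$ along rays, and then applying Hardy's inequality, we find
\begin{align}
r\,|a|(x,y)&\leq C\sup_{Y'}|a|+C\int_r^{r_0}\tau\,|f|(x,\tau y/r)\,d\tau\ ,\label{eq:ray}\\
\int_{U_x}|a|^2&\leq C\sup_{Y'}|a|^2+C\int_{U_x}r^2|f|^2\ .\label{eq:hardy}
\end{align}
If $k_i$ is the degree of $u$ on a normal sphere, the energy identity gives $\|F_A\|^2-\|F_B\|^2=k_i\vol(P)$. Hence $k_i=k$ for large $i$. We define $h=h_i>0$ by
\[
h^2=\int_Yr^2|f|^2+\sup_{Y'}|a|^2\ .
\]
Since the energy is bounded and $f\to0$ away from $P$, we have $h\to0$.

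\begin{defi}\label{def:modelled}
The sequence is \emph{modelled on} a smooth section $v$ of $\Mbf$ if there are $\lambda_i\to0$ such that, for almost every $x\in P$, the connections $\sigma_{\lambda_i}^*A_i$ on $N_x$ have locally bounded curvature, and $\sigma_{\lambda_i}^*a^V\to\abf_{v(x)}$ in $L^2_{loc}(N_x\setminus0)$.
\end{defi}

\section{A priori estimates}\label{sec:apriori}
In this section $(t_i,[A_i])$ is any sequence converging to $(B,kP)$. Fix a small radius $\rho_*\leq r_0/2$. Let $\eta$ be a smooth radial probability density on $\R^3$ that is positive precisely on the open unit ball, and let $\eta_\rho=\rho^{-3}\eta(\cdot/\rho)$. For $x\in P$ and $\rho\leq\rho_*$ we define
\[
m(x)=h^{-2}\int_{U_x}r^2|f|^2\ ,\qquad e(x)=\int_{U_x}|f^T|^2\ ,\qquad \Theta_\rho(x)=h^{-2}\rho^{-1}\int_{\BB_\rho(x)}e\ ,
\]
and we let $m_\rho(x)$ be the mean of $m$ with respect to $\eta_\rho$ in normal coordinates at $x$. The goal of this section is the following result.

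\begin{prop}\label{prop:apriori}
We have $\int_Pm\to1$ and $\int_Pe\leq Ch^2$. There is a constant $R_0$ such that
\begin{equation}\label{eq:neck}
|f|\leq Ch^2r^{-4}\quad\text{and}\quad|a|\leq Ch^2r^{-3}\qquad\text{for }r\geq R_0h\ .
\end{equation}
For $h\leq\rho\leq\rho_*/2$ we have $m_\rho+\Theta_\rho\leq C$ and
\begin{equation}\label{eq:subharmonic}
C^{-1}\Theta_{\rho/2}\leq m_\rho-m_{\rho/2}+C(\rho+h/\rho)\ .
\end{equation}
\end{prop}

\subsection{Decay on the neck}
We first show that a bound on the second moment implies sharp pointwise decay.

\begin{lemma}\label{lem:neck}
There are constants $L_0$ and $C$ with the following property. Fix $L\geq L_0$. Let $K=K_i\geq h_i$ tend to zero, and suppose that $h^2m_\rho\leq K^2$ on $P$ for $LK\leq\rho\leq\rho_*$. Then for large $i$ we have $|f|\leq CK^2r^{-4}$ and $|a|\leq CK^2r^{-3}$ on $\{r\geq4LK\}$.
\end{lemma}

\begin{proof}
Let $r(p)\geq LK$. The root mean square of $f$ over the ball of radius $r/2$ about $p$ is at most $CKr^{-3}$. If $L_0$ is large, $\varepsilon$-regularity applies on a ball whose radius is a fixed fraction of $r$, and it gives $|F_A|\leq C(1+Kr^{-3})$. On such balls $A$ therefore has Coulomb gauges with uniform scale invariant bounds. The elliptic system \eqref{eq:f} then gives, for small $\theta$ and $r(p)\geq2LK$,
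\begin{equation}\label{eq:meanvalue}
|f|(p)\leq C\Bigl(\fint_{\dist(\cdot,p)<\theta r}|f|^2\Bigr)^{1/2}+C\theta r\sup_{\dist(\cdot,p)<\theta r}|a|\ .
\end{equation}
Let $\Phi=\sup_{r\geq LK}r^3|f|$. By \eqref{eq:ray} we have $|a|\leq C(\Phi+K)r^{-2}$. For $r\leq2LK$ we already know that $r^3|f|\leq CK$. So \eqref{eq:meanvalue} gives $\Phi\leq C_\theta K+C\theta\Phi$. Choosing $\theta$ small, we obtain $|a|\leq CKr^{-2}$ for $r\geq LK$.

We now improve this by linear theory. Write $a=d_B\zeta+\alpha$ on $Y$, with $d_B^*\alpha=0$. Since $\psi\wedge F_B=0$, we have $L_B\alpha=(0,-*(\psi\wedge a\wedge a))$. The operators $L_B$ are uniformly invertible, so their Green kernels are $O(\dist^{-6})$. By \eqref{eq:hardy}, the integral of $|a|^2$ over any ball of radius $\rho\geq LK$ is at most $CK^2\rho^3$. We use the pointwise bound on the ball of radius $r/2$ about $p$, and this integral bound on the larger dyadic balls. The result is that $|\alpha|\leq CK^2r^{-3}$ for $r\geq2LK$. By interior estimates, the local root mean square of $d_B\alpha$ is at most $CK^2r^{-4}$ for $r\geq3LK$, and the $C^{1/2}$-norm of $\alpha$ on $Y'$ is at most $CK^2$.

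On $Y'$ the section $\zeta$ is harmonic with Neumann data $-\alpha(\partial_r)$. Hence $\|\zeta\|_{C^1(Y')}\leq CK^2$, and $|a|\leq CK^2$ on $Y'$. On $U$ we have $\nabla_r\zeta=-\alpha(\partial_r)$, so that $|\zeta|\leq CK^2r^{-2}$. It follows that
\[
f=d_B\alpha+[F_B,\zeta]+a\wedge a
\]
has local root mean square at most $CK^2r^{-4}$. For $4LK\leq r\leq8LK$, the last term of \eqref{eq:meanvalue} is at most $CK/r\leq CK^2r^{-4}$. We may therefore repeat the absorption argument with $\sup_{r\geq4LK}r^4|f|$ in place of $\Phi$. This proves the bound on $f$, and the bound on $a$ follows from \eqref{eq:ray}.
\end{proof}

\subsection{The second moment}
By \eqref{eq:f}, the stress-energy tensor
\[
S(\xi,\xi')=|f|^2g(\xi,\xi')-2\langle\iota_\xi f,\iota_{\xi'}f\rangle
\]
satisfies $|\dv S|\leq C|a||f|$. Let $\zeta\geq0$ be a function on $P$, pulled back to $U$. We test $S$ against $\beta X$, where
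\[
X=\zeta\,\nabla\tfrac{r^2}2-\tfrac{r^2}2\,\nabla\zeta\ .
\]
The symmetrised derivative of $X$ is $\zeta\nabla^2\frac{r^2}2-\frac{r^2}2\nabla^2\zeta$. Up to $O(r^2)$, the Hessian of $r^2/2$ is the vertical projection plus a horizontal term of size $O(r)$ given by the second fundamental form. That term is trace free, because $P$ is minimal. Hence
\begin{align*}
\langle S,\nabla^2\tfrac{r^2}2\rangle&=2|f^M|^2+4|f^H|^2+O(r|f^T|^2+r^2|f|^2)\ ,\\
\langle S,\nabla^2\zeta\rangle&=|f|^2\Delta_P\zeta+O\bigl(|\nabla^2_P\zeta|(|f^T|^2+r|f|^2)+|\nabla\zeta||f|^2\bigr)\ ,
\end{align*}
where $\Delta_P=\tr\nabla^2_P$. Together with \eqref{eq:hardy}, this gives
\begin{equation}\label{eq:stationary}
\int_P\zeta e\leq\frac{h^2}2\int_Pm\,\Delta_P\zeta+Ch^2\int_P(\zeta+|\nabla\zeta|)(1+m)+C\int_U|\nabla_P^2\zeta|\bigl(r^2|f^T|^2+r^3|f|^2\bigr)\ .
\end{equation}
The terms involving $\nabla\beta$ or $1-\beta$ are supported where $r\geq r_0/2$, and so they are included in the errors.

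\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Taking $\zeta=1$ in \eqref{eq:stationary} gives $\int_Pe\leq Ch^2$. Next, let $\zeta_0$ be the compactly supported radial solution of $\Delta\zeta_0=\eta_1-\eta_{1/2}$ on $\R^3$. It is positive on the open unit ball and vanishes outside. We take $\zeta=\rho^{-1}\zeta_0(\cdot/\rho)$ in normal coordinates, and we split the last integral in \eqref{eq:stationary} at $r=\theta\rho$, where $0<\theta\leq1$. This yields
\begin{equation}\label{eq:onescale}
C^{-1}\Theta_{\rho/2}\leq m_\rho-m_{\rho/2}+C\theta^2\Theta_\rho+C\rho(1+m_{2\rho})+\frac{C}{h^2\theta^2\rho^2}\sup_{r\geq\theta\rho}r^8|f|^2\ .
\end{equation}

Fix $\theta$ so small that the terms $C\theta^2\Theta_\rho$ can be absorbed when \eqref{eq:onescale} is summed over dyadic radii. Let $R$ be large, and let $K$ be the least number $\geq h$ such that $h^2m_\rho\leq K^2$ on $P$ for all $RK\leq\rho\leq\rho_*$. Since $m_\rho\leq C\rho^{-3}$, we have $K\to0$. With $K$ replaced by $C_\theta K$, the same bound holds for $\rho\geq\theta RK/4$. So if $R$ is large, Lemma \ref{lem:neck} gives $r^4|f|\leq C_\theta K^2$ for $r\geq\theta RK$.

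Let $\rho_0\leq\rho_*/2$ be small, and let $RK\leq\rho_1\leq\rho_0/2$. Summing \eqref{eq:onescale} over the radii $2\rho_1,4\rho_1,\ldots$ up to $\rho_0$, we find
\[
h^2\bigl(m_{\rho_1}+C^{-1}\Theta_{\rho_1}\bigr)\leq C_{\rho_0}h^2+C\rho_0K^2+C_\theta R^{-2}K^2\ .
\]
For $\rho_1\geq\rho_0/2$ this inequality is trivial. If $K>h$, then by minimality $h^2m_{\rho_1}(x)=K^2$ for some $x$ and some $\rho_1\geq RK$. Choosing $\rho_0$ small and $R$ large, we conclude that $K\leq Ch$.

This proves \eqref{eq:neck} and the bound on $m_\rho+\Theta_\rho$. By \eqref{eq:neck}, the contribution of $Y'$ to $h^2$ is $O(h^4)$, and so $\int_Pm\to1$. Finally, \eqref{eq:subharmonic} is \eqref{eq:onescale} with $\theta=(h/\rho)^{1/2}$ if $\rho\geq R_0^2h$, and otherwise it follows from the bounds just proved.
\end{proof}

\section{Uniform convergence of the bubbles}\label{sec:uniform}
We continue with an arbitrary sequence converging to $(B,kP)$. The main result of this section is Proposition \ref{prop:regularity}. It says that if most bubbles over a small ball are close to a given smooth instanton, then all bubbles over a smaller ball are.

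\subsection{Limits at the scale of the bubble}
Consider the connection $\widehat A=\pi^*B+\beta a$ on $N\setminus P$. In the gauge of $A$ it extends across $P$ as a Lipschitz connection, and it has charge $k$ on every fibre. Its curvature is $\pi^*F_B+f$, up to $O(r|a|)$ and an error $O(h^2)$ where $r\geq r_0/2$. We write
\[
\sigma_h^*\widehat A=\pi^*B+\abf+\varphi\ ,
\]
and we denote the vertical and mixed parts of its curvature by $\Fbf$ and $\Xi$. The restriction of $\abf$ to $N_x$ is the \emph{slice} at $x$. By \eqref{eq:neck}, we have $|\Fbf|\leq C|z|^{-4}$ and $|\abf|\leq C|z|^{-3}$ for $|z|\geq R_0$.

Since the charge is $k$, equations \eqref{eq:split} and \eqref{eq:hardy} give
\begin{equation}\label{eq:charge}
\int_{U_x}|f|^2=k+\int_{U_x}\bigl(|f^M|^2+2|f^H|^2\bigr)+O\Bigl(\int_{U_x}r|f^T|^2+h^2(1+m)\Bigr)\ .
\end{equation}
Set $\Lambda=1+e/h^2$, so that $\int_P\Lambda\leq C$. By \eqref{eq:neck} we have $m\leq C+R_0^2\int_{U_x}|f|^2$. With norms taken in $L^2(N_x)$, it follows that
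\begin{equation}\label{eq:slice}
\begin{gathered}
m+\|\Fbf\|^2\leq C(1+h^2\Lambda)\ ,\qquad\|\Fbf^+\|^2\leq Ch^2\Lambda\ ,\qquad\|\varphi/|z|\|^2\leq\|\Xi\|^2\leq C\Lambda\ ,\\
\|\gamma(\Xi)\|\leq C(h^2\Lambda)^{1/4}+C(h^2\Lambda)^{1/2}\ .
\end{gathered}
\end{equation}
The bound on $\varphi$ is Hardy's inequality, since $\partial_r\varphi$ is a component of $-\Xi$. For the last estimate we use \eqref{eq:split} and the bound $\|rf^T\|\leq\tau e^{1/2}+Ch^2/\tau$, valid for all $\tau\geq R_0h$. The remaining terms $\|r^2f\|$ and $\|ra\|$ are at most $Ch^2(|\log h|+e)^{1/2}$.

\begin{lemma}\label{lem:blowup}
Let $x_i\to x$, and suppose that $\Theta_{Rh}(x_i)\to0$ for some $R\geq1$. Magnify $A_i$ about $x_i$ by $h^{-1}$ in all seven directions. Then there is a finite set $\{z_j\}\subset N_x$ such that a subsequence converges smoothly on $\BB_R\times(N_x\setminus\{z_j\})$, up to gauge, to the pullback of an ASD connection $I$ on $N_x$. The energy measures converge to the product of Lebesgue measure with $|F_I|^2+\sum l_j\delta_{z_j}$. This measure on $N_x$ has mass $k$, and the $l_j$ are positive integers.
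\end{lemma}

\begin{proof}
After magnification, $f^T\to0$ in $L^2$ and $\dv S\to0$ in $L^1$. The limit of the energy measures is therefore invariant under horizontal translations. Its factor on $N_x$ has mass $k$, by \eqref{eq:charge} and \eqref{eq:neck}. We may apply $\varepsilon$-regularity away from the finitely many atoms whose mass exceeds a fixed threshold. The limiting connection has purely vertical and anti-self-dual curvature. It is thus a pullback, and it extends over the $z_j$. Comparing Chern--Simons invariants on small spheres about the $z_j$ shows that the $l_j$ are integers.
\end{proof}

There are no atoms if the slices at some sequence of points in $\BB_{Rh/2}(x_i)$ have bounded curvature, because $I$ then has charge $k$. Suppose that there are no atoms. By the decay of $\abf$ and $\Fbf$, after passing to a further subsequence we have $|z||\abf-\abf_I|\to0$ uniformly on the slices at $x_i$, for some framing of $I$. We then say that \emph{the slices at $x_i$ converge to} $I\in\Mbf$. In this case $e(x_i)\to0$ and $m(x_i)\to\msf(I)$.

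\subsection{Projection to the moduli bundle}

\begin{lemma}\label{lem:projection}
There is an exponent $\vartheta\in(0,\frac14]$ with the following property. For every $K$ there is $\varepsilon_K\in(0,1)$ such that on the open set
\[
O_K=\bigl\{x\in P\mid\sup\nolimits_{N_x}|\Fbf|<K\ ,\ h^2\Lambda(x)<\varepsilon_K\bigr\}
\]
there is a $C^1$ section $v_i$ of $\Mbf$, with values in a compact set depending only on $K$, satisfying
\begin{equation}\label{eq:vi}
|\nabla v_i|\leq C\Lambda^{1/2}\ ,\qquad|\Ffr_{t_i}v_i|\leq C_K(h^2\Lambda)^\vartheta\Lambda^{1/2}\ ,\qquad|m-\msf(v_i)|\leq C_K(h^2\Lambda)^\vartheta\ .
\end{equation}
If the slices at $x_i\in O_K$ converge, then $v_i(x_i)$ converges to the same limit.
\end{lemma}

\begin{proof}
Following \cite{Ta1}, we look for a self-dual form $\varpi$ on $N_x$ such that $I=\abf+d_\abf^*\varpi$ is ASD. Set $\|\varpi\|=\|\nabla\varpi\|_{L^2}+\sup(|\varpi|+|\nabla\varpi|)$, for $\varpi\in L^4$. The operator $2d_\abf^+d_\abf^*$ equals $\nabla^*\nabla$ plus a term of size $|\Fbf^+|$. By the inequalities of Kato and Sobolev, and local $W^{2,5}$ estimates, it has an inverse from $L^{4/3}\cap L^5$ to this space, with norm at most $C_K$. The decay of $\Fbf$ and interpolation bound the norm of $\Fbf^+$ in $L^{4/3}\cap L^5$ by $C_K(h^2\Lambda)^{1/5}$. The contraction principle now gives a solution with $\|\varpi\|\leq C_K(h^2\Lambda)^{1/5}$, depending differentiably on $x$. We set $v_i(x)=[I]$.

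On the ball $|z|\leq R$, the $L^2$-norm of $F_I-\Fbf$ is at most $C_KR^2(h^2\Lambda)^{1/5}$. So if $\varepsilon_K$ is small, $I$ has energy less than $\frac12$ in every small ball and outside a large ball. By Uhlenbeck compactness it lies in a compact set, and therefore $|F_I|\leq C_K|z|^{-4}$. It follows that
\[
|m-\msf(I)|\leq C_K\bigl(R^4(h^2\Lambda)^{1/5}+R^{-2}\bigr)\ .
\]
This gives the last estimate in \eqref{eq:vi}.

Now differentiate covariantly in a horizontal direction. We obtain $\dot I=\Xi+d_I^*\dot\varpi+\mathfrak r$, where
\[
\|\mathfrak r\|_{L^2}\leq C\|\varpi\|\bigl(\|\Xi\|_{L^2}+\|\dot\varpi\|_{L^4}\bigr)\ .
\]
Since $d_I^+\dot I=0$, the form $\dot I$ is orthogonal to $d_I^*\dot\varpi$. Hence
\[
C^{-1}\|\dot\varpi\|_{L^4}\leq\|d_I^*\dot\varpi\|_{L^2}\leq\|\Xi\|_{L^2}+\|\mathfrak r\|_{L^2}\ ,
\]
and so $\|\mathfrak r\|_{L^2}\leq C\|\varpi\|\,\|\Xi\|_{L^2}$. As $\nabla v_i=\pr_I(\Xi+\mathfrak r)$, the first two estimates follow from \eqref{eq:slice}. The final assertion holds because $\|\varpi\|\to0$ in that case.
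\end{proof}

We shall need to cut off $v_i$ so as to obtain functions on all of $P$. Let $g\in C^\infty_c(\Mbf)$, and choose $K$ larger than the curvature of all instantons in $\supp g$. If $\varepsilon_0$ is small and $i$ is large, the set
\[
\{x\in O_K\mid v_i(x)\in\supp g\ ,\ \Theta_h(x)\leq2\varepsilon_0\}
\]
is compact. Otherwise, we could apply Lemma \ref{lem:blowup} at points of such sets, with $\varepsilon_0\to0$, whose distance from $\partial O_K$ is $o(h)$. The limit would have no atoms and would lie in $\supp g$. This would force a ball of radius $h/2$ about these points to lie in $O_K$, which is a contradiction.

Let $\tilde e$ be a fixed multiple of the mean of $e$ with respect to $\eta_{2h}$, chosen so that $\Theta_h\leq\tilde e\leq C\Theta_{2h}$. Then
\begin{equation}\label{eq:cutoff}
[g]_i:=\chi(\tilde e/\varepsilon_0)\,g(v_i)
\end{equation}
extends by zero to a $C^1$ function on $P$. Set $\Lambda_*=\Lambda+h^{-2}\Theta_{2h}$. Since $\Theta_{2h}$ is bounded, we have
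\begin{equation}\label{eq:cutoffgrad}
|\nabla[g]_i|^2\leq C_g\Lambda_*\ ,\qquad\rho^2\fint_{\BB_\rho}\Lambda_*\leq C(\Theta_{2\rho}+\rho^2)\quad\text{for }\rho\geq2h\ .
\end{equation}

\subsection{From most slices to all slices}

\begin{prop}\label{prop:regularity}
For every compact set $\mathcal K\subset\Mbf$ and every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Let $v_0\in\mathcal K$ lie over $x_0$, and let $0<\rho_0\leq\varepsilon'$. Suppose that, for all $x$ in a subset of $\BB_{2\rho_0}(x_0)$ of relative measure greater than $1-\varepsilon'$, the slices at $x$ converge to a point within $\varepsilon'$ of $v_0$. Then for \emph{every} sequence $x_i\in\BB_{\rho_0}(x_0)$, a subsequence of the slices at $x_i$ converges to a point within $\varepsilon$ of $v_0$. Moreover, $\Theta_{\rho_i}(x_i)\to0$ whenever $\rho_i\to0$.
\end{prop}

\begin{proof}
Trivialise $N$ and $E$ near $x_0$, and choose coordinates on $M_k$ centred at $v_0$. All constants will be uniform for $v_0\in\mathcal K$. Let $g$ be supported in the coordinate chart and equal to $1$ near the origin. Set $\tilde v=[g]_iv_i$ and $Z=\{[g]_i\neq1\}$. All balls below are centred at $x_i$. We write $\tilde v_\rho$ for the mean of $\tilde v$ over $\BB_\rho$, and we define
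\[
\omega(\rho)=\fint_{\BB_\rho}|\tilde v-\tilde v_\rho|+\frac{|Z\cap\BB_\rho|}{|\BB_\rho|}\ ,\qquad\mu(\rho)=\rho+(h/\rho)^\vartheta\ ,\qquad\Omega=\omega+\mu\ .
\]
By hypothesis, $\omega(\rho_0)+|\tilde v_{\rho_0}|\leq C\varepsilon'$ for large $i$. In Steps 1 to 3 we assume that $\Omega(\rho)$ and $|\tilde v_\rho|$ are small.

\step{1} We bound the energy. The mean of $h^2\Lambda$ over $\BB_\rho$ is at most $C(h/\rho)^2$. Using \eqref{eq:vi} off $Z$ and \eqref{eq:slice} on $Z$, we get $\fint_{\BB_\rho}|m-\msf(\tilde v_\rho)|\leq C\Omega$. Since $m_\rho-m_{\rho/2}$ does not change when a constant is subtracted from $m$, the inequalities \eqref{eq:subharmonic} and \eqref{eq:cutoffgrad} give
\begin{equation}\label{eq:weakcacc}
\Theta_{\rho/2}+\rho^2\fint_{\BB_{\rho/4}}\Lambda_*\leq C\Omega\ .
\end{equation}

\step{2} We bound the measure of $Z$. Choose a second function $g'$, equal to $1$ near the origin and supported where $g=1$. Form $[g']_i$ with the same $K$ and a smaller threshold $\varepsilon_0$, so that $[g']_i=0$ on $Z$. By our smallness assumptions, $[g']_i=1$ on at least half of $\BB_{\rho/4}$. The Poincar\'e--Sobolev inequality for $W^{1,2}\subset L^6$, together with \eqref{eq:weakcacc}, now gives
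\[
|Z\cap\BB_{\rho/4}|\leq C\Omega^3\rho^3\ .
\]
The same inequality bounds the $L^6$-mean of $\tilde v-\tilde v_\rho$ over $\BB_{\rho/4}$ by $C\Omega^{1/2}$. Its $L^1$-mean is at most $C\Omega$. By interpolation, its $L^2$-mean is at most $C\Omega^{2/5}\Omega^{3/10}=C\Omega^{7/10}$.

\step{3} We prove decay. Let $\Dcal_0$ be the constant coefficient elliptic operator obtained by freezing the principal part of $\Ffr_{t_i}$ at $(x_i,\tilde v_\rho)$. By \eqref{eq:vi} and \eqref{eq:cutoffgrad},
\[
|\Dcal_0\tilde v|\leq C+C\Lambda_*^{1/2}\bigl(1_Z+(h^2\Lambda)^\vartheta+\rho+|\tilde v-\tilde v_\rho|\bigr)\ .
\]
The Cauchy--Schwarz inequality and the first two steps yield
\[
\rho\fint_{\BB_{\rho/4}}|\Dcal_0\tilde v|\leq C\rho+C\Omega^{1/2}\bigl(\Omega^{3/2}+\mu+\Omega^{7/10}\bigr)\leq C\bigl(\mu+\Omega^{6/5}\bigr)\ .
\]
Convolution with the fundamental solution shows that on $\BB_{\rho/4}$ the function $\tilde v$ differs from an element of $\ker\Dcal_0$ by at most $C(\mu+\Omega^{6/5})$ in $L^1$-mean. By the interior gradient estimate for $\ker\Dcal_0$, and by Step 2, we have for small $\theta$
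\[
\omega(\theta\rho)\leq C\theta\,\omega(\rho)+C_\theta\bigl(\mu(\rho)+\Omega(\rho)^{6/5}\bigr)\ .
\]
We fix $\theta$ with $C\theta\leq\frac14$. Since $\Omega$ is small, we obtain
\begin{equation}\label{eq:decay}
\omega(\theta\rho)\leq\tfrac12\omega(\rho)+C\mu(\rho)\ ,\qquad|\tilde v_{\theta\rho}-\tilde v_\rho|\leq C\omega(\rho)\ .
\end{equation}

The sum of $\mu$ over the radii $\theta^j\rho_0\geq Rh$ is at most $C(\rho_0+R^{-\vartheta})$. So if $\varepsilon'$ is small and $R$ is large, the smallness assumptions persist, and \eqref{eq:decay} can be iterated down to the radius $Rh$. Using \eqref{eq:weakcacc}, we conclude that for all large $R$
\begin{equation}\label{eq:endscale}
\limsup_i\bigl(\omega(Rh)+\Theta_{Rh}\bigr)\leq CR^{-\vartheta}\ ,\qquad\limsup_i|\tilde v_{Rh}|\leq C(\varepsilon'+R^{-\vartheta})\ .
\end{equation}
We also conclude that $\Theta_{\rho_i}\to0$ if $\rho_i\to0$ and $\rho_i/h\to\infty$.

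\step{4} We pass to the scale $h$ by a monotonicity formula. Consider the nonnegative tensor $\int_{U_x}\langle\iota_{e_a}f,\iota_{e_b}f\rangle$ on $P$, whose trace is $\int_{U_x}(|f^M|^2+2|f^H|^2)$. After magnifying $P$ about $x_i$ by $h^{-1}$, a subsequence converges to a matrix valued measure $\Sigma\geq0$ on $\R^3$. By \eqref{eq:charge}, the fibre integral of the horizontal part of $S$ converges to $(k+\tr\Sigma)\,\mathrm{id}-2\Sigma$.

Test $S$ against $\beta$ times the horizontal lift of a vector field that is fixed in the magnified coordinates. The error terms are bounded by the mean of $\int_{U_x}\bigl((h+r)|f|^2+h|a||f|\bigr)$ over a ball $\BB_{Rh}$, and this tends to zero. Hence $(\tr\Sigma)\,\mathrm{id}-2\Sigma$ is divergence free. Its trace is $\tr\Sigma$. Testing against radial vector fields, as for harmonic maps, shows that $R^{-1}\tr\Sigma(\BB_R)$ is nondecreasing in $R$. By \eqref{eq:endscale} it tends to zero as $R\to\infty$. So $\Sigma=0$, and $\Theta_{Rh}\to0$ for every $R$.

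Lemma \ref{lem:blowup} now applies for every $R$. By \eqref{eq:endscale}, for large $R$ the ball $\BB_{Rh}$ contains points of $O_K$ at which $|v_i|\leq C(\varepsilon'+R^{-\vartheta})$. The limit therefore has no atoms, and its curvature is less than $K$. Thus $\BB_{Rh}\subset O_K$, and $e\to0$ uniformly on this ball. By \eqref{eq:vi} we have $|\nabla v_i|=o(1/h)$ there, so that $\limsup|v_i(x_i)|\leq C\varepsilon'$. This proves the first assertion, and also the second when $\rho_i/h$ is bounded.
\end{proof}

From now on we write $w=h+r$.

\begin{cor}\label{cor:uniform}
Suppose that the sequence is modelled on $v$, and dilate $v$ so that $\int_P\msf(v)=1$. Then the following hold.
\begin{enumerate}
\item Whenever $x_i\to x$, the slices at $x_i$ converge to $v(x)$. In particular, $|f|\leq Ch^2w^{-4}$ on $Y$, and $h^2f^T$ and $e$ tend to zero uniformly.
\item For every $\varepsilon>0$ there is $\rho_0>0$ such that $\Theta_\rho\leq\varepsilon^2$ on $P$ for all $\rho\leq\rho_0$ and large $i$.
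\item We have $\Ffr_0v=0$. The forms $\varphi$ converge weakly in $L^2_{loc}$ to the bounded form $\varphi_v$, vanishing at infinity, for which $\nabla\abf_v-d_{\abf_v}\varphi_v\in\ker D_v$.
\end{enumerate}
\end{cor}

\begin{proof}
It suffices to prove this along a subsequence of any subsequence. We may thus assume that $e\to0$ and $\Theta_h\to0$ almost everywhere, and that $\lambda_i/h\to l\in[0,\infty]$. By \eqref{eq:charge}, no energy is lost in the convergence to $v(x)$. So \eqref{eq:neck} excludes $l=\infty$, and it gives $m\to l^2\msf(v)$ almost everywhere. By \eqref{eq:slice} this convergence holds in $L^1$, and therefore $l=1$. By Lemma \ref{lem:blowup}, the slices at almost every $x$ converge to $v(x)$. Items (1) and (2) now follow from Proposition \ref{prop:regularity} and the compactness of $P$.

Let $\varphi_\infty$ be a weak limit of the forms $\varphi$. By \eqref{eq:slice} we have $\Fcal_0(\abf_v+\varphi_\infty)=0$, that is,
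\[
\Ffr_0v=\gamma\bigl(d_{\abf_v}(\varphi_\infty-\varphi_v)\bigr)\ .
\]
Under the identification $T^*P\cong\Lambda^+N$, the right hand side is a nonzero multiple of $D_v^*(\varphi_\infty-\varphi_v)$. It is thus orthogonal to the left hand side. So both sides vanish, and $\varphi_\infty=\varphi_v$.
\end{proof}

\section{Bubbling with multiplicity one}\label{sec:one}
This section is devoted to the proof of Theorem \ref{thm:linear}. Let $G=\SU(2)$ and $k=1$. We proceed in several steps.

\step{1} The bubbles are centred. Let $\mathbf c(x)=\int_{N_x}z\,c(\Fbf)$. Since $c(F_{\widehat A})$ is closed,
\[
\langle\nabla_{e_a}\mathbf c,\nu\rangle=-2\int_{N_x}\langle\Xi_a,\iota_\nu(\Fbf^--\Fbf^+)\rangle\qquad\text{for }\nu\in N_x\ .
\]
The map $\nu\mapsto\iota_\nu\Fbf^-$ commutes with the $I_a$. Hence
\[
|\Dcal_N\mathbf c|\leq C\bigl(\|\gamma(\Xi)\|\,\|\Fbf\|+\|\Xi\|\,\|\Fbf^+\|\bigr)\ ,
\]
and this tends to zero in $L^1(P)$ by \eqref{eq:slice}. As $\Dcal_N$ is invertible, $\mathbf c\to0$ in $L^1(P)$.

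\step{2} We construct a two-valued limit. The functions $[g]_i$ of \eqref{eq:cutoff} are bounded in $W^{1,2}(P)$. After passing to a subsequence, we may assume that they converge almost everywhere for all $g$ in a countable dense set, and that $\mathbf c$, $e$ and $\Theta_h$ tend to zero almost everywhere.

At such a point $x$, any limit given by Lemma \ref{lem:blowup} is either a unit mass at the origin or a smooth centred instanton $(0,\pm s(x))$. In the first case $[g]_i(x)\to0$ for all $g$, and we put $s(x)=0$. In the second case $[g]_i(x)\to g(0,\pm s(x))$. The limit therefore does not depend on the subsequence. In both cases $m(x)\to|s(x)|^2$. By \eqref{eq:slice} this convergence holds in $L^1$, so that $s$ is bounded and $\int_P|s|^2=1$.

We may pass to weak limits in \eqref{eq:vi}, since the factor $\chi(\tilde e/\varepsilon_0)$ differs from $1$ only on sets whose measure tends to zero. We find that $|\nabla s|$ is bounded almost everywhere on $\{s\neq0\}$ by a fixed multiple of the weak $L^2$-limit of $\Lambda^{1/2}$, and that the Dirac equation holds almost everywhere on this set. By truncation near $s=0$, the single valued tensor $s\otimes s$ belongs to $W^{1,2}$.

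\step{3} The limit is continuous. Write $m^\infty=|s|^2$. By \eqref{eq:subharmonic},
\begin{equation}\label{eq:limitsub}
C^{-1}\rho^{-1}\int_{\BB_{\rho/2}}|\nabla s|^2\leq m^\infty_\rho-m^\infty_{\rho/2}+C\rho\ .
\end{equation}
So $m_\rho^\infty+2C\rho$ decreases as $\rho=2^{-j}\to0$. Its limit is an upper semicontinuous representative of $m^\infty$. This representative is continuous at its zeros.

Now let $m^\infty(x_0)>0$. Upper semicontinuity and the convergence of the means imply that $\fint_{\BB_\rho}|m^\infty-m^\infty(x_0)|\to0$. Moreover, the right hand side of \eqref{eq:limitsub} tends to zero. By Poincar\'e's inequality, on small balls about $x_0$ the section $\pm s$ is arbitrarily close in measure to a constant of squared norm $m^\infty(x_0)$. Proposition \ref{prop:regularity} thus applies at $x_0$ for every $\varepsilon$. It follows that $\pm s$ has a continuous representative, and that the slices converge to it locally uniformly on $\{s\neq0\}$.

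\step{4} There is no local monodromy. Let $V\subset P$ be a ball, and trivialise $N$, $E$ and the bundle of $A_i$ over $V$. Here we use that $A_i$ is smooth along all of $P$. The identification $u$ has a limit along each ray as $r\to0$, and so it defines a continuous map
\[
u_i:V\longrightarrow C^0(S^3,\SU(2))/\SU(2)=\Omega^3S^3\ ,
\]
where $\SU(2)$ acts by left multiplication. The form $u_i^{-1}du_i$ is the limit of the pullback of $\abf$ to the spheres $|z|=\tau$ as $\tau\to0$.

The radial form of a centred instanton of charge one is
\[
\frac{\lambda^2}{\lambda^2+|z|^2}\,q\,(u_0^{-1}du_0)\,q^{-1}\ ,
\]
where $u_0:S^3\to\SU(2)$ is an isometry, $\lambda$ is proportional to $|s|$, and $\pm q\in\SO(3)$ corresponds to $\pm s/|s|$. Let $\Gamma$ be a loop in $V\cap\{s\neq0\}$. By Step 3, $u_i$ converges to $[qu_0q^{-1}]$ uniformly along $\Gamma$. Since $u_i$ is defined on all of $V$, this limiting loop is null-homotopic in $\Omega^3S^3$.

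Conjugation on $S^3$ is the one-point compactification of the standard action of $\SO(3)$ on $\R^3$. So the map $\pm q\mapsto[qu_0q^{-1}]$ induces the $J$-homomorphism $\pi_1(\SO(3))\to\pi_4(S^3)$, which is an isomorphism \cite{Wh}. Hence $\pm q$ is null-homotopic along $\Gamma$. In other words, $\pm s$ has a continuous single valued lift on $V\cap\{s\neq0\}$.

\step{5} Extend this lift by zero to $V$. It is the limit in $W^{1,2}$ of its truncations $(|s|-\tau)_+\,s/|s|$ as $\tau\to0$, and it satisfies the Dirac equation almost everywhere. It is therefore a smooth harmonic spinor. By unique continuation and the connectedness of $P$, it vanishes on no open set, and any two such local lifts differ by a locally constant sign. These signs define a class in $H^1(P,\Z/2)$. After twisting the spin structure by this class, the lifts glue to a global harmonic spinor. This completes the proof of Theorem \ref{thm:linear}.\qed

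\section{A neighbourhood of the ideal point}\label{sec:unique}
In this section we prove Theorems \ref{thm:unique} and \ref{thm:collar}. Until the last subsection, $G$ and $k$ are arbitrary, and $(t_i,[A_i])$ is modelled on $v$, normalised as in Corollary \ref{cor:uniform}.

\subsection{A coercive estimate}
For a $1$-form $b$ we set
\[
\Lcal b=\bigl(d_A^*b,*(\psi\wedge F_{A+b})\bigr)=L_Ab+*(\psi\wedge b\wedge b)\ .
\]
Over $U$ we split $\Lambda^0\oplus\Lambda^1$ as $(\R\oplus T^*P)\oplus N^*$. Then
\[
L_Ab=\Dcal^Hb+\Dcal^Vb+O(r|\nabla b|+|b|)\ ,
\]
where $\Dcal^H$ and $\Dcal^V$ are the horizontal and vertical Dirac operators coupled to $A$. The operator $\Dcal^H$ preserves the two summands, and $\Dcal^V$ interchanges them. We write $\Dcal^Vb=Db^V+D^*b^H$; up to normalisation, $D=d_A^*\oplus d_A^+$ on the fibres. The Weitzenb\"ock formulas say that $D^*D$ and $DD^*$ differ from the vertical rough Laplacian by terms of size $|F_A^-|$ and $|F_A^+|$ respectively. Likewise, $(\Dcal^H)^2$ differs from the horizontal rough Laplacian by $O(1+|f^H|)+O(r)\nabla^V$. The anticommutator of $\Dcal^H$ and $\Dcal^V$ is Clifford multiplication by $F_A^M$, which interchanges the summands. Finally,
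\[
*(\psi\wedge b\wedge b)=\mathfrak q+O(|b||b^H|+r|b|^2)\ ,
\]
where $\mathfrak q$ is a multiple of $(b^V\wedge b^V)^+$ and lies in the first summand.

The term $\mathfrak q$ is too large to be treated as an error, and so we include it in the quantity to be estimated. For $b$ supported in $U$, define functions on $P$ by
\[
n_b(x)^2=\int_{N_x}\bigl(|\nabla^Hb|^2+|\nabla^Vb^H|^2+|Db^V+\mathfrak q|^2\bigr)\ ,\qquad p_b(x)^2=\int_{N_x}|b|^2\ .
\]

\begin{prop}\label{prop:coercive}
There is $\varepsilon_1>0$ such that, for large $i$, every $1$-form $b$ of class $W^{1,2}$ on $Y$ with $|b|\leq\varepsilon_1h^{1/2}w^{-3/2}$ satisfies
\[
\|n_{\beta b}\|_{L^2(P)}\leq C\bigl(\|\Lcal b\|_{L^2}+\|b\|_{L^2}\bigr)\ .
\]
\end{prop}

Applying this to $\tau b$ and letting $\tau\to0$, we see that the same estimate holds for all $b$ if we omit $\mathfrak q$ and replace $\Lcal$ by $L_A$. We call this the \emph{linear version}.

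\begin{proof}
Since $\Lcal(\beta b)=\beta\Lcal b+O(|b|)$, we may assume that $b$ is supported in $U$. The hypothesis implies that $w|b|\leq\varepsilon_1$ and $\|b\|_{L^4(N_x)}\leq C\varepsilon_1$. By Corollary \ref{cor:uniform} we have $w^2|F_A|\leq C$. The Weitzenb\"ock formula and the Sobolev inequality on $N_x$ then give
\begin{equation}\label{eq:fibre}
\begin{gathered}
\|w\nabla^Vb\|_{L^2}\leq C_0r_0n_b+Cp_b\ ,\qquad\|b^H\|_{L^4}\leq Cn_b\ ,\\
\|b\|_{L^4}+\|\nabla^Vb\|_{L^2}\leq C(n_b+p_b/h)\ ,
\end{gathered}
\end{equation}
where $C_0$ is an absolute constant.

\step{1} We expand $\|\Dcal^Hb+D^*b^H+(Db^V+\mathfrak q)\|^2_{L^2}$ by the formulas above. The only cross term that they do not cover is
\[
|\langle\Dcal^Hb,\mathfrak q\rangle|=|\langle b^H,\Dcal^H\mathfrak q\rangle|\leq C\int_P\|b^H\|_{L^4}\|b\|_{L^4}\|\nabla^Hb\|_{L^2}\leq C\varepsilon_1\|n_b\|^2\ .
\]
By \eqref{eq:fibre}, this term and the errors $r|\nabla b|$ and $|b||b^H|$ can be absorbed if $r_0$ and $\varepsilon_1$ are small. We use \eqref{eq:split} to bound $F_A^+$, and we obtain
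\begin{equation}\label{eq:pregarding}
\|n_b\|^2\leq C\bigl(\|\Lcal b\|^2+\|b\|^2\bigr)+C\int_U\beta\bigl(|f^M||b||b^H|+|f^H||b|^2\bigr)\ .
\end{equation}
The factor $\beta$ may be inserted because $f$ is bounded where $\beta\neq1$.

\step{2} We use \eqref{eq:pregarding} to improve the estimates for $f^T$. Let $\xi$ be the horizontal lift of a vector field on $P$. Its flow preserves the vertical bundle and its metric. It changes the horizontal bundle by $O(r)$. Differentiating \eqref{eq:split} along this flow, and using Cartan's formula and \eqref{eq:f}, we find
\[
|\psi\wedge d_A\iota_\xi f|\leq C(|f^T|+r|f|+|a|)\ .
\]
The same bound holds for $d_A^*\iota_\xi f$, because the vertical part of $d\xi^\flat$ is $O(r)$. So $b=\beta\iota_\xi f$ satisfies $\|L_Ab\|+\|b\|\leq Ch$.

Let $\xi$ run through a finite set of vector fields spanning $TP$, and let $n$ be the sum of the functions $n_b$ in their linear version. Set $p(x)=\|\beta f^T\|_{L^2(N_x)}$. Then $|\nabla p|\leq C(n+p)$ and $\|\beta f^H\|_{L^4(N_x)}\leq Cn$. The linear version of \eqref{eq:pregarding}, together with \eqref{eq:fibre}, gives
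\begin{equation}\label{eq:n}
\|n\|^2\leq Ch^2+C\int_Pp\,(n+p/h)\,n\ .
\end{equation}
By Corollary \ref{cor:uniform}, we have $\sup p\to0$, and the mean of $p$ over a ball of radius $\rho\leq\rho_0$ is at most $C\varepsilon h/\rho$. Let $p^*$ be the maximal function of $|\nabla p|$. Then $p\leq C\rho\,p^*+C\varepsilon h/\rho$ for all $\rho\leq\rho_0$. Optimising in $\rho$ as in \cite{He}, we get $p^2\leq C\varepsilon h\,p^*+C_\varepsilon h^2$, and hence
\[
h^{-1}\|p^2\|_{L^2}\leq C\varepsilon\|n\|+C_\varepsilon h\ .
\]
For small $\varepsilon$, the inequality \eqref{eq:n} and Sobolev's inequality on $P$ now imply
\begin{equation}\label{eq:second}
\|n\|_{L^2(P)}+\|p\|_{L^6(P)}\leq Ch\ .
\end{equation}

\step{3} We return to a general $b$ and estimate the last integral in \eqref{eq:pregarding} fibre by fibre. Its first term is at most $Cp(n_b+p_b/h)n_b$. Where $n_b\geq p_b/h$, the second term is at most $\|\beta f^H\|_{L^2}\|b\|^2_{L^4}\leq Cp\,n_b^2$. Elsewhere it is at most $\|\beta f^H\|_{L^4}\|b\|_{L^4}\|b\|_{L^2}\leq Cn\,p_b^2/h$. By \eqref{eq:second}, the integral is therefore bounded by
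\[
o(1)\|n_b\|^2+C\|p_b\|_{L^3}\|n_b\|+C\|p_b\|^2_{L^4}\ .
\]
Now $|\nabla p_b|\leq n_b$, and $W^{1,2}(P)$ is compactly embedded in $L^4(P)$. So $\|p_b\|_{L^4}\leq\varepsilon\|n_b\|+C_\varepsilon\|b\|$ for every $\varepsilon>0$, and the proposition follows.
\end{proof}

\subsection{The scale, and a common gauge}\label{sec:scale}
For $0<\ell\leq r_0/2$ we define
\[
\Psi(A,\ell)=\int_U\chi(r/\ell)\,\pi^*\vol_P\wedge c(F_A)\ ,\qquad\Psi_\infty(v,l)=\int_P\int_{N_x}\chi(|z|/l)\,|F_{v(x)}|^2\ ,
\]
using the volume form of $g_0$ on $P$. By Corollary \ref{cor:uniform}, $\Psi(A,lh)\to\Psi_\infty(v,l)$ locally in $C^1$ as a function of $l$. The limit increases from $0$ to $k\vol(P)$. It has positive derivative, since the curvature of an instanton cannot vanish on an open set. Moreover, $\Psi(A,lh)$ is $O(l^4)$ for small $l$, and it is $k\vol(P)+O(l^{-4}+r_0^4)+o(1)$ for large $l$. For large $i$ the equation
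\[
\Psi(A,\ell)=\tfrac k2\vol(P)
\]
therefore has a unique solution, which is nondegenerate. This is the \emph{scale} $\ell$ of $(t,[A])$. The ratio $\ell/h$ converges to a number $l_0>0$ that depends only on $v$.

Let $(t_i',[A_i'])$ be a second sequence modelled on $v$, with the same scales. We mark the objects attached to it by a prime. Note that $h'/h\to1$. We have no bound for $t'-t$ in terms of $h$, and so we first remove the variation of the background connection. Set
\[
A''=A'-\bigl(1-\chi(r/h)\bigr)(B_{t'}-B_t)\ .
\]
For $r\geq2h$ we have $A''=B_t+a'$, and so $F_{A''}=F_{B_t}+f'-[(B_{t'}-B_t)\wedge a']$. Along $P$, every $\psi_t$ annihilates the anti-self-dual vertical forms. Together with Corollary \ref{cor:uniform} this gives
\begin{equation}\label{eq:source}
|\psi_t\wedge F_{A''}|\leq C|t'-t|\bigl(\beta|f'^T|+h^2w^{-3}\bigr)\ ,\qquad\|\psi_t\wedge F_{A''}\|_{L^2}\leq Ch|t'-t|\ .
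\end{equation}

\begin{lemma}\label{lem:gauge}
For large $i$ the bundles of $A$ and $A'$ can be identified in such a way that $b=A''-A$ satisfies $d_A^*b=0$ and $|b|\leq o(1)\,h^{1/2}w^{-3/2}$. The identification differs from $u'u^{-1}$ by $o(1)$ uniformly.
\end{lemma}

\begin{proof}
On $\{r\geq h\}$ we start with the identification $u'u^{-1}$. Then $|b|\leq Ch^2r^{-3}$. By Corollary \ref{cor:uniform}, $h|b|\to0$ uniformly on $\{h\leq r\leq Rh\}$ for each $R$. For the horizontal part this follows by integrating $f^M$ and $f'^M$ along rays. So the required bound holds on $\{r\geq h\}$.

On $\{r\leq h\}$, identify the two bundles with pullbacks from $P$ by radial parallel transport. Then $u'u^{-1}$ is independent of $r$. Both sequences of slices converge to the same framed instanton. So the angular derivative of $u'u^{-1}$ is $o(1)$, and its horizontal covariant derivative is $o(1/h)$. Over $h/2\leq r\leq h$ we deform it along geodesics to its centre of mass over the normal sphere. This gives a global identification with $|b|\leq o(1)h^{1/2}w^{-3/2}$.

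It remains to arrange that $d_A^*b=0$. Let $\|b\|_*$ be the supremum of $w^{3/2}$ times the $L^8$-mean of $b$ over the ball of radius $w/2$. We claim that the solution of $d_A^*d_A\xi=d_A^*b$ satisfies
\begin{equation}\label{eq:laplace}
\sup w^{1/2}|\xi|+\|d_A\xi\|_*\leq C\|b\|_*\ .
\end{equation}
The first eigenvalue of $d_A^*d_A$ is bounded below. Otherwise, Kato's inequality would produce a nonzero $B$-parallel section on $Y\setminus P$. Hence $\|\xi\|_{L^2}\leq C\|b\|_{L^2}\leq C\|b\|_*$. Since $w^2|F_A|\leq C$, we have uniform $W^{1,8}$ estimates on balls of radius comparable to $w$. Patching solutions of Dirichlet problems on such balls, we obtain $\xi_0$ satisfying \eqref{eq:laplace}, such that $d_A^*d_A(\xi-\xi_0)$ has local $L^8$-means at most $Cw^{-5/2}\|b\|_*$. By Kato's inequality and the scalar estimate $\int_Y\dist(p,\cdot)^{-5}w^{-5/2}\leq Cw(p)^{-1/2}$, we get $w^{1/2}|\xi-\xi_0|\leq C\|b\|_*$. The local estimates then give \eqref{eq:laplace}.

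The gauge transformation $e^\xi$ changes $b$ into $b+d_A\xi+O\bigl(|\xi|(|b|+|d_A\xi|)\bigr)$. Since $\|b\|_*=o(h^{1/2})$ and $w\geq h$, the contraction principle and \eqref{eq:laplace} give $\xi$ with $\sup|\xi|=o(1)$ for which the new form satisfies $d_A^*b=0$ and $\|b\|_*=o(h^{1/2})$. By \eqref{eq:source} we have $|\Lcal b|\leq o(1)h^2w^{-4}$. Local elliptic estimates now give the pointwise bound.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $b$ be as in Lemma \ref{lem:gauge}, and suppose that
\[
\nu=\|b\|_{L^2}+h|t'-t|
\]
is positive along a subsequence. We may assume that $h(t'-t)/\nu$ converges to a number $\dot t$. By \eqref{eq:source} and Proposition \ref{prop:coercive}, we have $\|n_{\beta b}\|\leq C\nu$. We examine $b/\nu$ in three regions.

\step{1} Away from $P$. On compact subsets of $Y\setminus P$, \eqref{eq:source} gives $|\Lcal b|\leq Ch\nu$. So a subsequence of $b/\nu$ converges in $L^2_{loc}(Y\setminus P)$ to a square integrable solution of $L_{B_0}\alpha=0$. The equation holds across $P$, which has codimension four. Since $B_0$ is acyclic, $\alpha=0$.

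\step{2} The neck. Let $D_0$ be the operator $D$ for the trivial connection on $\R^4$. By the Stein--Weiss inequality \cite{SW}, convolution with $|y|^{-3}$ maps $L^2(r^{2\kappa+2}dy)$ to $L^2(r^{2\kappa}dy)$ for $-2<\kappa<1$. Set $\varrho=\min(1,r/Rh)^{1/2}$. We split $D_0\alpha$ at $r=Rh$, and we use $\kappa=\frac12$ for the inner part and $\kappa=0$ for the outer part. This shows that
\[
\|\varrho\,\alpha\|_{L^2}\leq C\|\varrho\,rD_0\alpha\|_{L^2}
\]
for compactly supported $\alpha$, with an absolute constant.

We apply this on each fibre, in the gauge $u$, to $b^V$ cut off to the region $R_1h\leq r\leq2r_1$. There the terms of order zero in $Db^V+\mathfrak q$ are at most $\bigl(CR_1^{-2}+Cr_1^2+o(1)\bigr)|b^V|/r$. They can be absorbed if $R_1$ is a fixed large number and $r_1$ is small. The outer cutoff contributes $o(\nu)$ by Step 1. For $b^H$ we use Hardy's inequality. Altogether, for $R\geq2R_1$,
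\[
\|b\|_{L^2(Rh\leq r\leq r_1)}\leq C(r_1+R^{-1/2})\,\nu+o(\nu)\ ,\qquad\|b^H\|_{L^2(r\leq Rh)}\leq CRh\nu\ .
\]

\step{3} The bubble. Write $(h/\nu)\,\sigma_h^*b=\bbf_i+\xi_i$, with vertical part $\bbf_i$ and horizontal part $\xi_i$. By \eqref{eq:fibre}, the forms $\bbf_i$ and their covariant derivatives are bounded in $L^2$ on compact subsets of $N$, with bounds independent of the subset. The same holds for $\nabla^V\xi_i$ and $\xi_i/|z|$. In the gauge $u$ the connection forms $\abf+\varphi$ are bounded in $L^2_{loc}$. So $\bbf_i$ is bounded in $W^{1,1}_{loc}$, while $|\bbf_i|$ is bounded in $W^{1,2}_{loc}$. Along a subsequence, therefore, $\bbf_i\to\bbf$ strongly and $\xi_i\to\xi$ weakly in $L^2_{loc}$. By Steps 1 and 2,
\begin{equation}\label{eq:nontrivial}
\|\bbf\|_{L^2(N)}+|\dot t|=1\ .
\end{equation}

The bound on $Db^V+\mathfrak q$ gains a factor $h$ under rescaling, and $h|b|\to0$ uniformly. So $D_v\bbf=0$ on almost every fibre. In other words, $\bbf$ is a vertical vector field $\dot v$ along $v$. It is of class $W^{1,2}$, by the bound on the horizontal derivative.

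Next, we pass to the limit in the mixed component of the equation
\[
\psi_t\wedge(d_Ab+b\wedge b)=\psi_t\wedge F_{A''}\ .
\]
On $\{r\leq Rh\}$, the term $(b\wedge b)^M$ and the error terms of \eqref{eq:split} for the left hand side are $o(\nu)$ in $L^2$, by \eqref{eq:fibre}. From the right hand side we subtract the same component of $\psi_{t'}\wedge F_{A'}=0$. As the error terms of \eqref{eq:split} depend smoothly on $t$, their difference is $o(h|t'-t|)$ in $L^2$. Let $\alpha_v=\abf_v+\varphi_v$. By Corollary \ref{cor:uniform} this is the limit for both sequences, and $\Fcal_0(\alpha_v)=0$. We obtain
\[
\gamma\bigl(\nabla\bbf+[\varphi_v,\bbf]-d_{\abf_v}\tilde\xi\bigr)+\dot t\,\partial_t\Fcal_t(\alpha_v)|_{t=0}=0\ ,\qquad\tilde\xi=\xi-\dot t\,\chi(|z|)\,\partial_t(\pi^*B_t)|_{t=0}\ .
\]
This says that the derivative of $\Fcal$ at $(0,\alpha_v)$ vanishes in the direction $(\dot t,\bbf+\tilde\xi)$. Now apply $\pr_v$, which removes the term containing $\tilde\xi$. Since $\Fcal_0(\alpha_v)=0$, differentiating \eqref{eq:proj} identifies the result as
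\[
d\Ffr_v(\dot v)+\dot t\,\partial_t\Ffr_t(v)|_{t=0}=0\ .
\]
As $v$ is unobstructed, $\dot t=0$ and $\dot v$ is a constant multiple of the infinitesimal dilation.

\step{4} We use the equality of the scales. The vertical part of $B_{t'}-B_t$ is $O(r|t'-t|)$, and so
\[
\Psi(A+b,\ell)-\Psi(A,\ell)=\Psi(A'',\ell)-\Psi(A',\ell)=O(h^2|t'-t|)\ .
\]
By the Chern--Simons formula, the left hand side is, up to sign,
\[
\int_Ud\chi(r/\ell)\wedge\pi^*\vol_P\wedge\bigl\langle b\wedge(2F_A+d_Ab+\tfrac23\,b\wedge b)\bigr\rangle\ .
\]
We multiply by $h/\nu$ and pass to the limit. Since $h|b|\to0$ uniformly, only the term linear in $b$ survives. So the derivative of $\Psi_\infty(\cdot,l_0)$ vanishes in the direction $\dot v$. But this derivative is nonzero on the infinitesimal dilation. Hence $\dot v=0$, which contradicts \eqref{eq:nontrivial}. We conclude that $t=t'$ and $[A]=[A']$ for large $i$.

\step{5} It remains to prove regularity. The operator
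\[
(\tau,\xi,b)\longmapsto L_A(\xi,b)+\tau*(\partial_t\psi_t\wedge F_A)
\]
has index one. Since the $\psi_t$ are closed, the Bianchi identity gives $d_A\xi=0$ on its kernel. So $\xi=0$, by the eigenvalue bound in the proof of Lemma \ref{lem:gauge}. Suppose that along a subsequence the kernel contains a nonzero element $(\tau,0,b)$ annihilated by $d\ell$. Subtract $\tau(1-\chi(r/h))\partial_tB_t$ from $b$, and project orthogonally onto $\ker d_A^*$. Steps 1 to 4 apply to the resulting form, with $\tau$ in place of $t'-t$, with the linear version of Proposition \ref{prop:coercive}, and with all nonlinear terms absent. They give a contradiction. So $d\ell$ is injective on the kernel. The kernel is thus one-dimensional, the operator is surjective, and $\ell$ is a coordinate on the local curve of solutions. Since $\ell$ is gauge invariant, the finite stabiliser of $A$ acts trivially on this curve.
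\end{proof}

\subsection{The collar}

\begin{proof}[Proof of Theorem \ref{thm:collar}]
Part (1) is contained in Theorem \ref{thm:linear}. For part (2), let $s$ span $\mathcal H$, with $\|s\|_{L^2}=1$. The hypotheses say that $v=(0,\pm s)$ is an unobstructed Fueter section. By Theorem \ref{thm:linear}, every sequence in $\Mcal$ converging to $(B,P)$ has a subsequence modelled on $v$.

Let $\Ucal_j\subset\Mcal$ be the open set on which $|t|<1/j$, the energy is within $1/j$ of $\|F_B\|^2+\vol(P)$, and $A$ is within $1/j$ of $B$ in $C^j(\{r\geq1/j\})$ for some identification of the bundles. A sequence converges to $(B,P)$ if and only if it eventually lies in every $\Ucal_j$. Arguing by contradiction, we deduce from Corollary \ref{cor:uniform} and Theorem \ref{thm:unique} that for some $j$ the following hold on $\Ucal_j$:
\begin{enumerate}
\item[(a)] all points are regular, and $\ell$ is an injective local diffeomorphism;
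\item[(b)] $C^{-1}h\leq\ell\leq Ch$ and $|f|\leq Ch^2w^{-4}$.
\end{enumerate}
We may also assume that the pairs $(B_t,P_t)$ are nondegenerate, and that all $\Dcal_{t,\mathfrak s}$ are invertible, for $0<|t|\leq1/j$.

Consider a sequence in $\Ucal_j$ with $\ell\to0$ and $t_i\to t_\infty$. By (b) and \eqref{eq:ray}, it converges to $(B_{t_\infty},P_{t_\infty})$. Part (1), applied at $t_\infty$, shows that $t_\infty=0$. Thus a sequence in $\Ucal_j$ converges to $(B,P)$ if and only if $\ell\to0$. In particular, for small $\varepsilon$ the set $\mathcal C=\Ucal_j\cap\{\ell<\varepsilon\}$ is contained in $\Ucal_{j+1}$, and so its closure in $\Mcal$ lies in $\Ucal_j$.

By (b), the curvature is bounded on any subset of $\mathcal C$ on which $\ell$ is bounded below. So $\ell:\mathcal C\to(0,\varepsilon)$ is proper. By (a) it is open and injective, and by Theorem \ref{thm:walpuski} its domain is not empty. It is therefore a diffeomorphism. Since $\mathcal C$ contains $\Ucal_{j'}$ for large $j'$, the set $\mathcal C\cup\{(B,P)\}$ is a neighbourhood of $(B,P)$ in $\overline\Mcal$, and $\ell$ extends to a homeomorphism from it onto $[0,\varepsilon)$.
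\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wall}]
The energy is bounded on $\Mcal_c$, so its closure in $\overline\Mcal$ is compact \cite{Ti}. By Theorem \ref{thm:collar}, this closure is a one-dimensional manifold with boundary. The boundary consists of the instantons at $t_\pm$ and of the pairs $(B,P)$ with $\mathcal H\neq0$, and it has an even number of points.
\end{proof}

\end{document}
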